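\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Ec{\mathcal{E}}
\def\al{\alpha}
\def\be{\beta}
\def\la{\lambda}
\def\ta{\theta}
\def\om{\omega}
\def\0{\varnothing}
\def\sm{\setminus}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\<{\langle}
\def\>{\rangle}
\def\dom{\mathrm{dom}}
\def\dist{\mathrm{dist}}
\def\Inv{\mathrm{Inv}}

\begin{document}

\title{Dense orbits for discontinuous standard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lossless digital filter of Chua and Lin is topologically transitive on its exceptional set whenever its
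 coefficient and its rotation number are irrational, and the triangle map of Casati and Prosen is weakly mixing
 whenever its jump is irrational.
The first result rules out barriers inside the exceptional set for all but countably many coefficients;
 the second settles the ergodicity problem for the triangle map.
\end{abstract}

\maketitle

\section{Introduction}
Write $\T$ for the circle $\R/\Z$, and fix a nonempty finite set $B\subset\T$.
Let $V$ be a real function on $\T\sm B$ whose derivative is a constant $K$.
The \emph{discontinuous standard map} associated with $V$ is the area preserving map
$$
f(q,p)=\bigl(q+p+V(q),\ p+V(q)\bigr)
$$
 of the torus $\T^2$.
It is undefined on the circles $\{b\}\times\T$ with $b\in B$.
The number $J_b=V(b+0)-V(b-0)$ is called the \emph{jump} at $b$.
We study the non-hyperbolic range $-4<K\le 0$, which contains two classical models.

If $K=0$, then $V$ is a step function.
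The \emph{triangle map} with parameters $\al$, $\be$ corresponds to $V=(\be+\al)/2$ on $(0,\frac12)$ and
 $V=(\be-\al)/2$ on $(\frac12,1)$; its jumps are $\pm\al$.

If $-4<K<0$, write $K=2\cos\ta-2$ with $0<\ta<\pi$.
The \emph{sawtooth map} corresponds to $B=\{0\}$ and $V(q)=Kq+c$ for $0<q<1$, where $c$ is any real number;
 its only jump is $-K$.
In the coordinates $x=q-p$, $y=q$, it becomes the \emph{lossless digital filter}
\begin{equation}
\label{e:filter}
(x,y)\mapsto (y,\ ay-x+c \bmod 1),\qquad a=2\cos\ta,\quad 0<y<1 .
\end{equation}

A point is \emph{singular} if some positive or negative iterate of $f$ is undefined at it.
A point that is neither singular nor periodic is \emph{aperiodic}.
The closure $E$ of the set of singular points is known as the \emph{exceptional set}.

\begin{mainthm}
\begin{enumerate}
\item Every sawtooth map with irrational $K$ has aperiodic points.
If $\ta/\pi$ is also irrational, then a residual subset of $E$ consists of aperiodic points
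 whose forward orbits are dense in $E$.
\item Suppose that $K=0$. Then $f$ is weakly mixing with respect to area if and only if some jump is irrational.
It is ergodic if and only if $V$ takes an irrational value.
\end{enumerate}
\end{mainthm}

Thus the triangle map is weakly mixing exactly when $\al\notin\Q$, and it is ergodic unless both $\al$ and $\be$ are rational.
No Diophantine conditions are involved.
The formula for $f$ also defines a map of the cylinder $\T\times\R$, and our proof of (1) shows that
 the momentum $p$ is not confined there.

\begin{thm}
\label{t:unb}
Consider a sawtooth map with irrational $\ta/\pi$.
A residual subset of $E$ consists of aperiodic points whose lifts to the cylinder have unbounded forward orbits.
\end{thm}

In particular, a sawtooth map has aperiodic points unless $K=-1$, $-2$, $-3$.
In these three cases, it is an affine map of the torus of finite order.

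\subsection{Overview and related works}
Chua and Lin \cite{CL88} found that overflow makes the filter \eqref{e:filter} trace out fractal patterns.
Ashwin \cite{Ash97} identified the filter with the sawtooth map and gave numerical evidence that $E$ has positive area.
On the cylinder, the same map is the high energy normal form of piecewise smooth Fermi--Ulam models \cite{DD12}.
For irrational $\ta/\pi$, the complement of $E$ is well understood: it is a union of periodic elliptic islands \cite{Goe00}.
Little has been proved about the dynamics on $E$.
A basic question is whether an orbit can spread over all of $E$, or whether $E$ is divided by invariant curves;
 see the discussion in \cite{AGPR}.
Ashwin \cite{Ash96} reported non-smooth invariant curves for the filter.
By part (1) of the Main Theorem, at an irrational angle nothing of this kind can divide $E$ unless $a$ is rational.
The pictures of Ashwin's curve in \cite{Swi} are drawn for $a=1/2$, which suggests that
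 our hypothesis cannot be omitted.

For rational $\ta/\pi$, aperiodic points were found by renormalization when $a$ is a quadratic irrationality
 \cite{AKT01,KLV02,ABPS08}.
Hughes \cite{Hug12} relates the filter at certain rational angles to outer billiards on regular polygons,
 where aperiodic points exist by a theorem of Belyi, Kanel-Belov, Rukhovich and Timorin \cite{BKRT}.

Casati and Prosen \cite{CP00} derived the triangle map from billiards in thin triangles and
 found it numerically to be ergodic and mixing.
It was studied further in \cite{HDIPB09}.
In October 2026, Degli Esposti \cite{DE26} listed ergodicity, unique ergodicity and minimality of the generic
 triangle map as open.
Part (2) of the Main Theorem settles the first of these questions.
Two recent preprints \cite{OAI26a,OAI26b} announce ergodicity and weak mixing of billiards in triangles with an irrational angle.
Their statements do not cover the triangle map, which is a limiting model and not a billiard.

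\subsection{Methods}
Our starting point is the \emph{dynamic Hadwiger invariant} of \cite{BKRT}.
It pairs the lengths of the edges of a polygon exchange with the translation vectors on their two sides,
 and in \cite{BKRT} it serves to exclude periodicity.
A standard map slides the two sides of each discontinuity circle past each other by the jump $J$.
The corresponding invariant is $1\otimes J-J\otimes 1$, and it is nonzero exactly when $J$ is irrational.
For rational angles, we compute the invariant of \cite{BKRT} and then apply a theorem from that paper.

For irrational angles, we use the invariant in a different way.
It is the Sah--Arnoux--Fathi invariant of a rotation of the discontinuity circle, and its non-vanishing
 makes that rotation ergodic.
We show that the rotation preserves the closures of orbits that start on the circle.
This rests on a recurrence theorem for \emph{length} on the circle, which Poincar\'e's theorem does not provide.
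Its proof is a two-dimensional relative of Keane's proof of minimality for interval exchanges \cite{Kea75}.

For $K=0$, we show that every eigenfunction depends on $p$ alone.
It is then preserved by the same rotations, and the invariant decides whether it is constant.
The first of these two steps is analytic and does not come from \cite{BKRT}.
It is a positive commutator argument in the tradition of Mourre \cite{Mou81}.
It uses Fourier series in $p$ much as Forni and Moll \cite{FM25} use Fourier series in the direction of a geodesic.
We know \cite{OAI26a,OAI26b} only from their abstracts.
They prompted us to look for an analytic proof, and ours may well overlap with theirs.

\subsection{Organization of the paper}
Section \ref{s:slides} introduces slides and their invariants.
Sawtooth maps with rational angles are treated in Section \ref{s:rat}.
Section \ref{s:irr} deals with irrational angles; it completes part (1) of the Main Theorem and proves Theorem \ref{t:unb}.
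Part (2) is proved in Section \ref{s:step}.
Section \ref{s:sum} lists what remains open.

\section{Slides and their invariants}
\label{s:slides}
This section fixes notation and recalls what we need from \cite{BKRT}.

\subsection{Basic terminology}
The map $f$ is the \emph{kick} $(q,p)\mapsto(q,p+V(q))$ followed by the \emph{shear} $(q,p)\mapsto(q+p,p)$.
It is a homeomorphism from the complement of the \emph{cut} $S=\{q\in B\}$ onto the complement of
 $S'=\{q-p\in B\}$.
The domain $\dom(f^n)$ of each iterate is open.
For any set $Y$, we abbreviate $f^n(Y\cap\dom(f^n))$ to $f^n(Y)$.
The singular points form the union of the sets $f^{-n}(S)$ and $f^n(S')$ over all $n\ge0$.

\begin{dfn}[Slides]
The map $f$ extends to the circle $\{b\}\times\T$ by continuity from the right and from the left.
Denote these extensions by $f_+$ and $f_-$.
The \emph{slide} at $b$ is the map $f_-^{-1}\circ f_+$, that is, the rotation $p\mapsto p+J_b$ of this circle.
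\end{dfn}

\subsection{Dynamic invariants}
All tensor products are over $\Q$.
If an interval exchange translates intervals of lengths $\ell_i$ by $\tau_i$, then its
 \emph{Sah--Arnoux--Fathi invariant} is $\sum\ell_i\otimes\tau_i$.
For the rotation by $J\in[0,1)$, this gives
\begin{equation}
\label{e:saf}
(1-J)\otimes J+J\otimes(J-1)=1\otimes J-J\otimes 1 .
\end{equation}
Hence a slide has nonzero invariant if and only if the jump is irrational, that is, if and only if the slide is ergodic.

Let $L$ be the horizontal axis of $\R^2$, spanned by $e_1=(1,0)$.
For a vector $v$, set $[v]=\tau$ if $v=\tau e_1$, and $[v]=0$ if $v\notin L$.
The \emph{Hadwiger--Glur valuation} $\mu(P)$ of a polygon $P$ is the sum of $[v]$ over the edge vectors $v$
 of its positively oriented boundary.
It is additive under dissections and vanishes on parallelograms.

A \emph{polygon exchange} $g$ of a bounded open polygon $\Delta$, possibly disconnected, cuts $\Delta$ into
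 open convex polygons $P_i$ and reassembles it by translating each $P_i$ by a vector $v_i$.
Its \emph{dynamic Hadwiger invariant} is
$$
\Inv_L(g)=\sum_i\mu(P_i)\otimes v_i\in\R\otimes\R^2 .
$$
The exchange is \emph{unbranched} if $\Delta\sm\dom(g)$ consists of finitely many straight intervals with disjoint closures.

\begin{thm}[{\cite[Theorem 4.1]{BKRT}}]
\label{t:BKRT}
If $g$ is an unbranched polygon exchange with $\Inv_L(g)\ne0$, then there is a point
 at which all iterates of $g$ and $g^{-1}$ are defined and whose orbit is infinite.
\end{thm}

\section{Rational angles}
\label{s:rat}
In this section, $f$ is a sawtooth map with rational $\ta/\pi$, written in the form \eqref{e:filter}.
Its linear part $A(x,y)=(y,ay-x)$ is conjugate to a rotation of finite order $N\ge3$.

\subsection{Unfolding}
Let $Q$ be the open unit square, and set $m(x,y)=\lfloor ay-x+c\rfloor$.
The lines $ay-x+c\in\Z$ cut $Q$ into open convex polygons $P_j$, numbered so that $m=j$ on $P_j$.
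On $P_j$, we have $f(z)=Az+(c-j)e_2$, where $e_2=(0,1)$.
Set $u_k=A^{-k}e_1$ for $k\in\Z/N\Z$.
Then
$$
u_{-1}=-e_2,\qquad u_1=(a,1),\qquad u_{k-1}+u_{k+1}=au_k .
$$

Choose vectors $w_k$ so that the $N$ parallelograms $A^{-k}Q+w_k$ have disjoint closures.
On their union $\Delta$, define
$$
g(A^{-k}z+w_k)=A^{-k-1}f(z)+w_{k+1},\qquad z\in\textstyle\bigcup_jP_j .
$$
This map translates $A^{-k}P_j+w_k$ by $ju_k+d_k$, where $d_k=w_{k+1}-w_k-cu_k$.
So $g$ is a polygon exchange of $\Delta$.
It is unbranched, because each parallelogram is cut only along parallel chords.

\subsection{Computation of $\Inv_L(g)$}
Up to a nonzero integer factor, the answer is the invariant \eqref{e:saf} of the slide.

\begin{thm}
\label{t:inv}
We have $\Inv_L(g)=\gcd(N,2)\,(1\otimes ae_1-a\otimes e_1)$.
\end{thm}

\begin{proof}
Every edge of every $P_j$ is parallel to $u_0$, $u_{-1}$ or $u_1$.
Give the edge vectors of $P_j$ the weight $j$, and add them up over all $j$, separately in each direction.
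Since $\int_0^1\lfloor t-x\rfloor\,dx=t-1$, the horizontal and the vertical sums are
\begin{align*}
e_1\int_0^1\bigl(m(x,0)-m(x,1)\bigr)\,dx&=-au_0,\\
e_2\int_0^1\bigl(m(1,y)-m(0,y)\bigr)\,dy&=u_{-1}.
\end{align*}
The edge vectors of a polygon add up to zero, so the third sum is $au_0-u_{-1}=u_1$.
As $A$ preserves orientation, it follows that
$$
\sum_j j\,\mu(A^{-k}P_j)=[u_{k-1}]-a[u_k]+[u_{k+1}] .
$$
The vectors $d_k$ contribute nothing to the invariant, since $\sum_j\mu(A^{-k}P_j)=\mu(A^{-k}Q)=0$.
Therefore,
\begin{align*}
\Inv_L(g)&=\sum_k\bigl([u_{k-1}]-a[u_k]+[u_{k+1}]\bigr)\otimes u_k\\
&=\sum_k\bigl([u_k]\otimes au_k-a[u_k]\otimes u_k\bigr),
\end{align*}
 where we shifted the index and used $u_{k-1}+u_{k+1}=au_k$.
The only horizontal vectors among the $u_k$ are $u_0=e_1$ and, for even $N$, the vector $u_{N/2}=-e_1$.
Each of them contributes $1\otimes ae_1-a\otimes e_1$.
\end{proof}

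\begin{proof}[Proof of part (1) of the Main Theorem for rational $\ta/\pi$]
Since $a=K+2$ is irrational, $\Inv_L(g)\ne0$.
Let $A^{-k}z+w_k$ be the point given by Theorem \ref{t:BKRT}.
The whole $f$-orbit of $z$ lies in the open square $Q$, so $z$ is not singular.
If $f^n(z)=z$ with $n>0$, then $g^{nN}$ would fix the given point.
Hence $z$ is aperiodic.
\end{proof}

\section{Irrational angles}
\label{s:irr}
Now $f$ is a sawtooth map with irrational $\ta/\pi$.
It acts on a surface $M$, which is either the torus or the cylinder.
Give $M$ a flat metric in which the linear part $A$ of $f$ is a rotation, so that $f$ is a local isometry.
Write $|X|$ for the length of a subset $X$ of $S$ or $S'$.

The direction of $S'$ is the $A$-image of the direction of $S$.
So the sets $f^n(S')$ and $f^{-n}(S)$, $n\ge0$, consist of straight segments, and no two of these sets have the same direction.
In particular, the forward orbit is defined forever for all but countably many points of $S'$, and
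 so is the backward orbit for all but countably many points of $S$.

A small disk centered at a point of $S'$ is divided by $S'$ into two open \emph{half-disks} at that point.
Half-disks at points of $S$ are defined in the same way.

\begin{thm}
\label{t:rec}
For almost every $x\in S'$, the forward orbit of $x$ is either unbounded or enters every half-disk at $x$ infinitely many times.
The same holds for the backward orbits of points of $S$.
\end{thm}

We first derive our results from Theorem \ref{t:rec}.
Its proof occupies Section \ref{ss:needles}.

\subsection{Orbit closures}
Parametrize $S$ by $s(t)=(0,t)$ and $S'$ by $s'(t)=(t,t)$, in the coordinates $(q,p)$.
Then
$$
f_+(s(t))=s'(t+c),\qquad f_-(s(t))=s'(t+c+K).
$$
Let $\om_+(t)$ be the closure of the forward orbit of $s'(t)$, and let $\om_-(t)$ be the closure of the backward orbit of $s(t)$.
The next proposition says that the slide preserves these closures.

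\begin{prop}
\label{p:clos}
For almost every $t$, the following holds.
If one of the sets $\om_-(t)$, $\om_+(t+c)$, $\om_+(t+c+K)$ is compact, then all three coincide.
\end{prop}

\begin{proof}
Let $t'$ be $t+c$ or $t+c+K$.
Assume that $s(t)$ and $s'(t')$ satisfy the conclusion of Theorem \ref{t:rec}.
Suppose that $\om_+(t')$ is compact, and let $O$ be a neighborhood of $f^{-n}(s(t))$, where $n\ge0$.
On one of the two sides of $S'$, the map $f^{-1}$ takes half-disks at $s'(t')$ to half-disks at $s(t)$.
Since $f^{-n}$ is continuous near $s(t)$, the map $f^{-n-1}$ takes some half-disk at $s'(t')$ into $O$.
The orbit of $s'(t')$ enters this half-disk at a time $k>n$, so it is in $O$ at time $k-n-1$.
Thus $\om_-(t)\subset\om_+(t')$.

Reversing time, we see that compactness of $\om_-(t)$ implies the opposite inclusion.
So if either set is compact, then both are, and they are equal.
\end{proof}

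\begin{lem}
\label{l:baire}
Let $M$ be the torus, and let $G\subset\T$ have full measure.
Then the forward orbits of the points $s'(t)$ with $t\in G$ together form a dense subset of $E$.
Aperiodic points form a residual subset of $E$.
\end{lem}

\begin{proof}
The closure of the union of these orbits lies in $E$ and contains every $f^n(S')$.
By Proposition \ref{p:clos}, it contains $\om_-(t)$ for almost every $t$, hence every $f^{-n}(S)$.
This proves the first claim.

Let $O$ be an open set meeting $E$.
By the first claim and Theorem \ref{t:rec}, it contains a point $f^n(x)$, where $x\in S'$ is recurrent.
Then it also contains $f^k(x)$ for some $k>n$.
So $O\cap E$ contains segments of $f^n(S')$ and of $f^k(S')$, which have different directions.
It follows that every compact segment meets $E$ in a set that is nowhere dense in $E$.
Hence the singular points form a meager subset of $E$.
Finally, $E$ contains no periodic points, since a small disk around a periodic point
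 is rotated by an iterate of $f$ and has no singular points.
\end{proof}

\subsection{Dense orbits and unbounded orbits}

\begin{proof}[Proof of part (1) of the Main Theorem for irrational $\ta/\pi$]
On the torus, Proposition \ref{p:clos} gives $\om_+(t+K)=\om_+(t)$ for almost every $t$.
Since $K$ is irrational, the slide is ergodic.
So, for each open set $O$, the Borel set $\{t\mid\om_+(t)\cap O\ne\0\}$ has measure $0$ or $1$.
Letting $O$ run through a countable base, we see that $\om_+(t)$ is the same set for almost all $t$.
By Lemma \ref{l:baire}, this set is $E$.

Fix a recurrent point $x\in S'$ whose forward orbit is dense in $E$.
If an open set $O$ meets $E$, then this orbit visits $O$ at arbitrarily late times.
Hence the open set $\bigcup_{n\ge0}f^{-n}(O)$ contains the whole orbit, and its intersection with $E$ is dense in $E$.
Intersect these sets over all members $O$ of a countable base that meet $E$, and then with the set of aperiodic points in $E$.
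The result is the required residual set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unb}]
Apply Proposition \ref{p:clos} to the cylinder.
For almost every $t$, compactness of $\om_+(t)$ would imply $\om_+(t)=\om_+(t+jK)$ for all $j\in\Z$.
This is impossible, because $K\ne0$ and the points $s'(t+jK)$ form an unbounded set.
Thus almost every point of $S'$ has an unbounded forward orbit.

The change of $p$ along a piece of an orbit depends only on the projection of that piece to the torus.
Let $O_k\subset\T^2$ be the open set of points at which some forward iterate is defined and changes $p$ by more than $k$ in absolute value.
It contains the forward orbits of almost all points of $S'$.
By Lemma \ref{l:baire}, the aperiodic points of $E\cap\bigcap_kO_k$ form a residual subset of $E$.
\end{proof}

\subsection{Needles}
\label{ss:needles}
It remains to prove Theorem \ref{t:rec}.
Informally, we attach a short segment to each point that fails to return, and follow the segment until it is cut.
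The places where the segments are cut occupy at least as much length as the points we started with.
However, they are confined to a set whose length tends to zero as the segments get shorter.

\begin{proof}[Proof of Theorem \ref{t:rec}]
We treat forward orbits; for backward orbits, replace $f$ with $f^{-1}$ and interchange $S$ and $S'$.
Fix a compact set $\Omega\subset M$ and a half-disk $H$ of small radius $r$ at a point $x_0\in S'$.
Let $X$ be the Borel set of points of $S'$ within distance $r/2$ of $x_0$ whose forward orbits
 are defined forever, stay in $\Omega$, and avoid $H$.
It is enough to show that $|X|=0$.
Indeed, countably many such sets $X$ cover all points $x$ with a bounded orbit that avoids some half-disk at $x$.
Also, an orbit entering every half-disk at $x$ enters each of them infinitely many times.

Take $0<\delta<r/4$.
The \emph{needle} $\sigma_x$ at $x\in X$ is the open segment of length $\delta$ that
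 starts at $x$, is perpendicular to $S'$, and lies in $H$.
Let $\tau(x)\in\{0,1,\dots,\infty\}$ be the least $n$ such that $f^n(\sigma_x)$ meets $S$.
For finite $n\le\tau(x)$, the map $f^n$ moves $\sigma_x\cup\{x\}$ rigidly.

\emph{Step 1: the sets $f^n(\sigma_x)$, where $x\in X$ and $0\le n\le\tau(x)$, are pairwise disjoint.}
For equal $n$, this follows from injectivity.
Suppose that $f^n(\sigma_x)$ meets $f^k(\sigma_y)$, where $n<k$.
Then the segment $f^{k-n}(\sigma_y\cup\{y\})$ meets $\sigma_x$, so it lies within distance $2\delta$ of $x$.
It avoids $S'$, as does the whole image of $f$.
Hence it lies in $H$.
In particular $f^{k-n}(y)\in H$, contrary to $y\in X$.

\emph{Step 2: $\tau$ is finite almost everywhere on $X$.}
Take the union of the needles with $\tau=\infty$.
Its forward images are disjoint, have equal areas, and lie in the $\delta$-neighborhood of $\Omega$.
So this union has area zero.

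\emph{Step 3: the cut points occupy length at least $|X|$.}
Suppose that $\tau(x)=n<\infty$.
Since $f^n(x)\notin S$, the segment $f^n(\sigma_x)$ crosses $S$ transversally.
Let $\gamma(x)\in S$ be its first crossing.
By Step 1, the map $\gamma$ is injective.
Split its domain into countably many Borel pieces so that, on each piece, $n$ is constant, $f^n$ lifts to a single
 isometry of the plane, and the needles cross a single lift of $S$.
On such a piece, $\gamma$ is an isometry onto a subset of a line, followed by the projection
 of that line to the lift of $S$ in the direction perpendicular to the former.
This is an affine map that does not decrease length.
Therefore $|\gamma(X)|\ge|X|$.

\emph{Step 4: the cut points occupy little length.}
Let $Z\subset\Omega$ be the closure of the union of the forward orbits of all points of $X$.
This set does not depend on $\delta$.
For $n\ge0$, the open set $f^n(H)$ contains no point $f^k(y)$ with $y\in X$.
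Indeed, $k\ge n$ would give $f^{k-n}(y)\in H$, while $k<n$ would put $y\in S'$ in the image of $f$.
Hence $f^n(H)$ is disjoint from $Z$, and so $\gamma(x)\notin Z$.
On the other hand, $\gamma(x)$ is within distance $\delta$ of $f^{\tau(x)}(x)\in Z$.
By Step 3,
$$
|X|\le\bigl|\{z\in S\mid 0<\dist(z,Z)<\delta\}\bigr| .
$$
The sets on the right have finite length and decrease to the empty set as $\delta\to0$.
Thus $|X|=0$.
\end{proof}

\section{Step functions}
\label{s:step}
In this section, $K=0$.
Consider the unitary operator $Uv=v\circ f^{-1}$ on $L^2(\T^2)$.

\begin{thm}
\label{t:eig}
Every eigenfunction of $U$ depends on $p$ only.
\end{thm}

\begin{proof}[Proof of part (2) of the Main Theorem assuming Theorem \ref{t:eig}]
If $Uu=\la u$ and $u=u(p)$, then $u(p-\nu)=\la u(p)$ almost everywhere, for every value $\nu$ of $V$.
Hence $u$ is invariant under all slides.
If some jump is irrational, then that slide is ergodic and $u$ is constant.
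So $f$ is weakly mixing.
If some value $\nu$ is irrational, the same equation with $\la=1$ shows that $f$ is ergodic.

Conversely, if all jumps lie in $\frac1N\Z$, then $e^{2\pi iNp}$ is a nonconstant eigenfunction.
If all values of $V$ lie in $\frac1N\Z$, then this function is invariant.
\end{proof}

For the rest of the section, fix an eigenfunction $u$ with eigenvalue $\la$, and set $W=\la^{-1}U$.
Write $\hat v(n,k)$ for the coefficient of $e^{2\pi i(nq+kp)}$ in the Fourier series of $v$.
Let $D=\frac1{2\pi i}\frac{\partial}{\partial q}$; this operator multiplies $\hat v(n,k)$ by $n$.
Norms without a subscript are $L^2$ norms.

\subsection{Approximate eigenfunctions}
Call the circles $p=\mathrm{const}$ \emph{horizontal}.
Since $V$ is locally constant, $f$ translates every horizontal arc disjoint from $S$ onto a horizontal arc.
So $U$ commutes with $D$ away from the cut.

\begin{lem}
\label{l:appr}
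For every $\varepsilon>0$, there are functions $g_\ell$, $\ell=1,2,\dots$, with $\|g_\ell-u\|\le\varepsilon$ and the following properties.
Setting $h_\ell=Wg_\ell$ and $r_\ell=h_\ell-g_\ell$, we have $Dh_\ell=WDg_\ell$ and, as $\ell\to\infty$,
$$
\|Dg_\ell\|=O(\ell),\qquad \|r_\ell\|=O(1/\ell),\qquad \|Dr_\ell\|=O(1).
$$
\end{lem}

\begin{proof}
The open set $\dom(f^\ell)$ has full measure and is a disjoint union of maximal open horizontal arcs.
None of them is a full circle, since every horizontal circle meets $S$.
Let $\rho(z)$ be the distance from $z$ to the nearer end of its arc, and set $\rho=0$ outside of $\dom(f^\ell)$.
If $0<\rho(z)<t$, then the segment from $z$ to that end is translated until the end lands in $S$.
So $f^j(z)$ is within horizontal distance $t$ of $S$ for some $0\le j<\ell$.
It follows that the set $\{\rho<t\}$ has area at most $2t\ell\,\#B$.

Choose a smooth function $\psi$ with $\|\psi-u\|\le\varepsilon/2$, and then $\eta>0$ with
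 $\|\psi\|_\infty\sqrt{2\eta\,\#B}\le\varepsilon/2$.
Set
$$
G_\ell=\psi\cdot\min(1,\ell\rho/\eta).
$$
Then $\|G_\ell-u\|\le\varepsilon$.
On each arc, $G_\ell$ is Lipschitz with a uniform constant $O(\ell)$ and tends to zero at both ends.
For $0\le j\le\ell$, the map $f^j$ translates the arcs onto disjoint horizontal arcs.
Hence $U^jG_\ell$, extended by zero outside of these arcs, is Lipschitz with the same constant on every horizontal circle.
Its distributional derivative in $q$ thus equals its pointwise derivative, and
$$
DW^jG_\ell=W^jDG_\ell,\qquad \|DG_\ell\|=O(\ell)\qquad(0\le j\le\ell).
$$
Define $g_\ell=\frac1\ell\sum_{j=0}^{\ell-1}W^jG_\ell$.
Since $Wu=u$, we have $\|g_\ell-u\|\le\varepsilon$.
The other claims follow from the last display and the identity $r_\ell=(W^\ell G_\ell-G_\ell)/\ell$.
\end{proof}

\subsection{A positive commutator}
Fix $\kappa\in\Z$, and let $\Pi$ be the orthogonal projection onto the Fourier modes with $k>\kappa$.
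It commutes with $D$.
It also commutes with the action of the kick, which rotates each vertical circle.
The action of the shear takes the mode $(n,k)$ to the mode $(n,k-n)$.
Therefore $C=W\Pi W^{-1}-\Pi$ multiplies $\hat v(n,k)$ by $\mathbf 1_{k+n>\kappa}-\mathbf 1_{k>\kappa}$.
This number is zero or has the sign of $n$, so the weights
$$
m_\kappa(n,k)=n\,(\mathbf 1_{k+n>\kappa}-\mathbf 1_{k>\kappa})
$$
 are nonnegative.
Define
$$
\Ec_\kappa(v,w)=\sum_{n,k}m_\kappa(n,k)\,\hat v(n,k)\,\overline{\hat w(n,k)} .
$$
If $v$, $w$ and $Dw$ are in $L^2$, then the series converges absolutely to $\<Cv,Dw\>$.
Since $Dh_\ell=WDg_\ell$ and $W$ is unitary, for every $v\in L^2$ we obtain
\begin{equation}
\label{e:vir}
\Ec_\kappa(Wv,h_\ell)=\<\Pi v,Dg_\ell\>-\<\Pi Wv,Dh_\ell\> .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:eig}]
Fix $\varepsilon>0$, and take the functions of Lemma \ref{l:appr}.
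Pass to a subsequence along which $g_\ell$ converges weakly to a function $g$.
Then $\|g-u\|\le\varepsilon$.
Since $r_\ell\to0$, the functions $h_\ell$ also converge weakly to $g$, and $Wg=g$.

First apply \eqref{e:vir} to $v=g_\ell$.
As $D$ is symmetric and commutes with $\Pi$,
\begin{align*}
\Ec_\kappa(h_\ell,h_\ell)&=\<\Pi g_\ell,Dg_\ell\>-\<\Pi h_\ell,Dh_\ell\>\\
&=-\<\Pi r_\ell,Dh_\ell\>-\<\Pi Dg_\ell,r_\ell\>=O(1).
\end{align*}
Thus the sequences $\hat h_\ell$ are bounded in the Hilbert space of sequences that are square summable with the weights $m_\kappa$.
They converge to $\hat g$ termwise.
Hence $\hat g$ belongs to this space and is their weak limit there.
In particular, $\Ec_\kappa(g,h_\ell)\to\Ec_\kappa(g,g)$.

Next apply \eqref{e:vir} to $v=g$.
This gives
$$
\Ec_\kappa(g,h_\ell)=-\<\Pi g,Dr_\ell\> .
$$
The functions $Dr_\ell$ are bounded in $L^2$, and each of their Fourier coefficients tends to zero because $r_\ell\to0$.
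So they tend to zero weakly, and $\Ec_\kappa(g,g)=0$.

The function $g$ does not depend on $\kappa$.
Given $(n,k)$ with $n\ne0$, take $\kappa=\min(k,k+n)$.
Then $m_\kappa(n,k)=|n|$, and so $\hat g(n,k)=0$.
Thus $u$ is within distance $\varepsilon$ of a function of $p$.
Since $\varepsilon$ is arbitrary, $u$ itself is a function of $p$.
\end{proof}

This completes the proof of the Main Theorem.

\section{Further perspectives}
\label{s:sum}
The same invariant, that of a slide, yields aperiodic points, dense orbits or weak mixing,
 according to whether the linear part is a rational rotation, an irrational rotation or a shear.
Several well-known questions are beyond the reach of our arguments.
We do not know whether $E$ has positive area for irrational $\ta/\pi$, as the computations in \cite{Ash97} suggest.
For the triangle map, we do not prove mixing, minimality or unique ergodicity.
The following problems are closer to the methods used here.
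\begin{itemize}
\item For rational $K$ and irrational $\ta/\pi$, the slide is periodic and its invariant vanishes.
Decide whether $E$ is then divided by invariant curves, starting with $a=1/2$.
\item Determine the rational angles at which the sawtooth map of the cylinder has unbounded orbits.
\item Extend part (1) of the Main Theorem to functions $V$ with several irrational jumps.
The difficulty is to show that different discontinuity circles give the same orbit closure.
\end{itemize}

\end{document}
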